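\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbf{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cD}{\mathcal{D}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\numberwithin{equation}{section}

\begin{document}

\title[The optimal range of blow-up and slow decay]
{The optimal range of infinite time blow-up and slow decay for the six dimensional energy-critical heat equation with self-similarly decaying initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 35K58, Secondary 35B40, 35B44}
\keywords{Energy-critical heat equation, Forward self-similar solution, Bubble tower, Threshold solution.}

\begin{abstract}
We study radial solutions of $\partial_tu=\Delta u+|u|u$ in $\R^6$ for which $|x|^2u(x,0)$ has a finite limit at infinity.
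We prove that every global solution splits into a forward self-similar solution and finitely many bubbles of alternating signs, and we find the laws of their scales.
A tower of any height with a positive outermost bubble exists over the self-similar profile with central value $A$ if and only if $A\le 2/5$.
For $A\ne0$, existence was previously known for one bubble and small $|A|$.
At $A=2/5$, nonnegative threshold solutions with an exactly self-similar tail decay like $24\,t^{-1}\log t\,\log\log t$.
\end{abstract}

\maketitle

\section{Introduction}
This paper concerns the large time behavior of radial solutions of
\begin{equation}\label{eq:main}
\left\{
\begin{aligned}
&\partial_tu=\Delta u+|u|u&&\mbox{ in }\R^6\times(0,\infty),\\
&u(\cdot,0)=u_0\in L^\infty(\R^6).
\end{aligned}
\right.
\end{equation}
The nonlinearity is energy-critical, and the positive radial steady states are the Aubin--Talenti bubbles
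\[
U_\lambda(x):=\lambda^{-2}U(x/\lambda),\qquad U(y):=\left(1+|y|^2/24\right)^{-2},\qquad\lambda>0.
\]

Fila--King \cite{FK12} predicted how threshold solutions of the critical heat equation depend on the tail of $u_0$, for tails which decay faster than the self-similar one.
Solutions with the predicted rates were constructed in \cite{DMW20,LWZZ24,WZZ24,WZ25}.
In dimension six, Harada \cite{Ha25} found finite energy solutions whose bubble spreads, concentrates or oscillates.
Jeong--Kim \cite{JK26} then classified all $\dot H^1$-bounded radial solutions, starting from the soliton resolution of Aryan \cite{Ar24}, and constructed towers of alternating bubbles with any radial $\dot H^1$ tail.
For higher dimensions, see \cite{DMW21,KM25}.

We treat the self-similar decay
\begin{equation}\label{eq:tail}
\lim_{|x|\to\infty}|x|^2u_0(x)=\ell\in\R,
\end{equation}
which excludes $u_0\in\dot H^1(\R^6)$ unless $\ell=0$.
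For $A\in\R$, let
\[
\theta_A(x,t)=t^{-1}\Theta_A(|x|/\sqrt t),\qquad\Theta_A(0)=A,\qquad\ell_A:=\lim_{r\to\infty}r^2\Theta_A(r),
\]
be the forward self-similar solution of Haraux--Weissler \cite{HW82}.
Naito \cite{Na20} gave conditions under which \eqref{eq:tail} leads to the decay rate $t^{-1}$.
In contrast, Hisa--Takahashi--Zhanpeisov \cite{HTZ26} glued a bubble of scale comparable to $t^{5A/4}$ to $\theta_A$, provided that $|A|$ is sufficiently small.
Their remainder is bounded by $t^{-1}$ times a power of $\log t$.
Our aim is to remove the smallness assumption and to show that there are no other radial dynamics.

As notation, put $f(u):=|u|u$, and write $g_1\lesssim g_2$ if $g_1\le Cg_2$ for large $t$.
Fix a smooth radial function $0\le\chi\le1$ which equals $1$ on $B_1$ and $0$ outside $B_2$.
For $A\in\R$, $J\ge0$ and $\iota=\pm1$, we call a global solution a \emph{tower of type $(A,J,\iota)$} if there are positive $C^1$ functions $\lambda_1,\dots,\lambda_J$ such that, with $\lambda_0(t):=\sqrt t$,
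\begin{equation}\label{eq:tower}
\begin{gathered}
u=\theta_A+\iota\sum_{j=1}^J(-1)^{j-1}U_{\lambda_j(t)}+v,\\
\sum_{j=1}^J\frac{\lambda_j(t)}{\lambda_{j-1}(t)}+\sup_{x\in\R^6}\left(\lambda_J(t)^2+|x|^2\right)|v(x,t)|\to0\quad\mbox{ as }t\to\infty.
\end{gathered}
\end{equation}

Our first result gives existence.

\begin{theorem}\label{thm:exist}
Let $A\le2/5$ and $J\ge1$.
Then there is a radial $u_0$ satisfying \eqref{eq:tail} with $\ell=\ell_A$ whose solution is a tower of type $(A,J,1)$.
If $A<2/5$, then $\lambda_1(t)=(c+o(1))t^{5A/4}$ for some $c>0$.
If in addition $J=1$, then for some $\kappa>0$,
\begin{equation}\label{eq:rem}
|v(x,t)|\lesssim t^{-1}\left(1+|x|/\lambda_1(t)\right)^{-2}+t^{-\kappa}\left(t+|x|^2\right)^{-1}.
\end{equation}
For $J=1$, the solution is nonnegative if $0\le A\le2/5$ and changes sign if $A<0$.
\end{theorem}

Thus every rate $\|u(t)\|_\infty\approx t^{\sigma}$ with $\sigma>-1$ occurs.
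The second result shows that the list in Theorem \ref{thm:exist} is complete.

\begin{theorem}\label{thm:class}
Let $u_0$ be radial and satisfy \eqref{eq:tail}.
If the solution $u$ is global, then it is a tower of some type $(A,J,\iota)$ with $\ell_A=\ell$.
If $J\ge1$, then $\iota A\le2/5$, and the scales can be chosen so that
\begin{equation}\label{eq:laws}
\frac{t\dot\lambda_1}{\lambda_1}\to\frac{5\iota A}4,\qquad
\frac{\lambda_{j-1}^2\dot\lambda_j}{\lambda_j}\to-\frac54\quad(2\le j\le J).
\end{equation}
If $J=1$, then $v=At^{-1}T(x/\lambda_1)+o(t^{-1})$ uniformly in $x$, where $T\not\equiv0$ is the bounded function in \eqref{eq:T}.
\end{theorem}

Consequently, a type $(A,J,\iota)$ with $J\ge1$ occurs if and only if $\iota A\le2/5$, and the factor $t^{-1}$ in \eqref{eq:rem} is optimal for $A\ne0$.
The third result identifies the slowly decaying solutions among threshold solutions and gives the rate at the endpoint.

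\begin{theorem}\label{thm:pos}
Let $u_0\ge0$ be radial and satisfy \eqref{eq:tail}, and assume that its solution $u$ is global.
\begin{enumerate}
\item[(i)] If $\ell>\ell_{2/5}$, then $J=0$.
If $\ell\le\ell_{2/5}$, then $J\le1$, and $A\in[0,2/5]$ is determined by $\ell$.
\item[(ii)] Let $\ell\le\ell_{2/5}$, and let $0\not\equiv\psi_0\ge0$ be bounded, radial and compactly supported.
Let $\alpha_*$ be the supremum of all $\alpha\ge0$ for which the solution with datum $u_0+\alpha\psi_0$ is global.
Then the solution with datum $u_0+\alpha_*\psi_0$ is a tower of type $(A,1,1)$.
\item[(iii)] If $u_0(x)=\ell_{2/5}|x|^{-2}$ for large $|x|$ and $J=1$, then
\[
\|u(t)\|_\infty=(24+o(1))\,\frac{\log t\,\log\log t}{t}.
\]
\end{enumerate}
\end{theorem}

Part (ii) applies to every nonnegative radial tail with $\ell\le\ell_{2/5}$.
Indeed, after removing its part in a large ball, the datum lies below $\theta_{1/2}(\cdot,1)$, since $\ell_{1/2}>\ell_{2/5}$ by Proposition \ref{pro:prof}.

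The ansatz and the exponent $5A/4$ are due to \cite{HTZ26}.
In the finite energy case, where $A=0$, the alternation of signs and the inner scale laws are due to \cite{JK26}.
That paper also excludes finite time blow-up of $\dot H^1$-bounded solutions and gives a finer law for $\lambda_1$.
Theorem \ref{thm:class} assumes no bound on the solution and allows large infinite energy backgrounds.
All our results are restricted to radial solutions.

The construction in \cite{HTZ26} uses the gluing method of \cite{CDM20}, with $|A|$ as a small parameter.
We use instead one compactness statement, Proposition \ref{pro:key}, for both classification and construction.
It combines the doubling argument of \cite{PQS07} with a linear Liouville theorem, in the spirit of \cite{DDW20}.
Unstable directions, including those of $\Theta_A$, are handled by a topological argument as in \cite{CMM11}.

In Section \ref{sec:prof}, we study the profiles $\Theta_A$.
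Section \ref{sec:dec} gives the bubble decomposition.
In Section \ref{sec:mod}, we derive the scale laws and prove Theorem \ref{thm:class}.
Theorems \ref{thm:exist} and \ref{thm:pos} are proved in Sections \ref{sec:con} and \ref{sec:pos}, respectively.

\section{Self-similar profiles}\label{sec:prof}
Throughout the paper, we use the variables
\[
z=x/\sqrt t,\quad s=\log t,\quad r=|z|=e^\rho,\quad w=tu,\quad V=r^2w=|x|^2u.
\]
Set $K:=e^{r^2/4}$, $F(V):=2V^2-|V|^3/3$ and $\cL:=\Delta+\frac12z\cdot\nabla+1$.
The equation takes the equivalent forms
\begin{equation}\label{eq:sim}
w_s=\cL w+f(w),\qquad r^2KV_s=(KV_\rho)_\rho-KF'(V).
\end{equation}
The quantity $H:=\frac12V_\rho^2-F(V)$ satisfies
\begin{equation}\label{eq:H}
H_\rho=r^2V_\rho\left(V_s-\tfrac12V_\rho\right).
\end{equation}
We write $V_A:=r^2\Theta_A$ and $\cL_A:=\cL+2|\Theta_A|$.

Let $L^2_K$ and $H^1_K$ be the radial Lebesgue and Sobolev spaces with weight $K$.
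We recall from \cite{EK87} that $\cL$ is self-adjoint in $L^2_K$ with form domain $H^1_K$ and compact resolvent, that $\cL\le-2$, and that $\|K^{1/2}\varphi\|_{L^3}\le C\|\varphi\|_{H^1_K}$.
Hence $\cL_A$ also has discrete spectrum.
Its eigenfunctions and their gradients have Gaussian decay.

\begin{proposition}\label{pro:prof}
\begin{enumerate}
\item[(i)] The map $A\mapsto\ell_A$ is odd and continuous, and its level sets are countable.
For $A>0$, $\Theta_A$ is positive and decreasing, and $\ell_A>0$.
\item[(ii)] For every $\ell\in\R$, there is a stationary solution $V$ of \eqref{eq:sim} on a half-line with $V(\infty)=\ell$.
If $\ell$ is close to $4$, there is one on $\R$ with $3<V<5$.
\item[(iii)] If $0\le A\le2/5$ and $\ell_{A'}=\ell_A$, then $A'=A$.
Hence $\ell_A$ is increasing on $[0,2/5]$, and $\ell_{A'}>\ell_{2/5}$ for $A'>2/5$.
\end{enumerate}
\end{proposition}

We prepare two lemmas.

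\begin{lemma}\label{lem:gauss}
Let $w_1,w_2$ solve \eqref{eq:sim} for $r\ge R$ and $s\in\R$, with $|w_i-\ell r^{-2}|\le Cr^{-4}$.
Then $\varphi:=w_1-w_2$ satisfies $|\varphi|+|\nabla\varphi|+|\varphi_s|\le C'e^{-r^2/6}$ for $r\ge R+1$, where $C'$ depends only on $C$, $R$ and $\ell$.
\end{lemma}

\begin{proof}
We have $\varphi_s=(\cL+c)\varphi$ with $c=O(r^{-2})$, and
\begin{equation}\label{eq:bar}
\cL e^{-r^2/5}=-\left(\tfrac75+\tfrac{r^2}{25}\right)e^{-r^2/5},\qquad\cL r^{-3}\le-\tfrac12r^{-3}.
\end{equation}
Thus $C''(e^{-r^2/5}+e^{-(s-s_0)/4}r^{-3})$ is an upper barrier for $|\varphi|$ for large $r$ and $s\ge s_0$.
Let $s_0\to-\infty$, and apply interior estimates on cylinders of size $1/r$.
\end{proof}

The next identity is a generalized Pohozaev identity in the sense of \cite{SW13}.
For Pohozaev arguments giving uniqueness of profiles with small $\ell$, see \cite{Na08}.

\begin{lemma}\label{lem:poh}
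Let $A\ge0$.
Set $\mathsf a:=r^6e^{3r^2/10}$, $\Lambda\varphi:=\mathsf a\varphi_r+\frac13\mathsf a'\varphi$ and
\[
G:=\mathsf a\left[\frac{2\Theta_A-4/5}r+\Theta_A'+\left(\frac{\Theta_A}5-\frac4{25}\right)r-\frac3{500}r^3\right].
\]
If $\varphi\in C^2(\R^6)$ is radial and its derivatives up to order two are $O(e^{-r^2/6})$, then
\begin{equation}\label{eq:poh}
\int_0^\infty\Lambda\varphi\,(\cL_A\varphi+\varphi^2)\,dr=-\int_0^\infty G\varphi^2\,dr.
\end{equation}
\end{lemma}

\begin{proof}
Put $m:=5/r+r/2$ and $q:=1+2\Theta_A$, so that $\cL_A\varphi=\varphi''+m\varphi'+q\varphi$ and $\mathsf a'=\frac65m\mathsf a$.
With $\mathsf b:=\mathsf a'/3$ and $\mathsf c:=\mathsf aq+\mathsf bm-\mathsf b'$, differentiation gives
\[
\left(\tfrac12\mathsf a\varphi'^2+\mathsf b\varphi\varphi'+\tfrac12\mathsf c\varphi^2+\tfrac13\mathsf a\varphi^3\right)'
=\Lambda\varphi\,(\cL_A\varphi+\varphi^2)+\left(\tfrac12\mathsf c'-\mathsf bq\right)\varphi^2.
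\]
Moreover,
\[
\tfrac12\mathsf c'-\mathsf bq=\mathsf a\left[\tfrac15mq+\tfrac12q'-\tfrac6{125}m^3-\tfrac8{25}mm'-\tfrac15m''\right]=G.
\]
The boundary terms vanish at $0$ and at $\infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:prof}]
Let $A>0$.
By \eqref{eq:H}, $H$ decreases from $H(-\infty)=0$ along $V_A$.
Hence $0<V_A<6$ and $|V_A'|<5$.
The equation $(r^5K\Theta_A')'=-r^5K(\Theta_A+\Theta_A^2)$ gives $\Theta_A'<0$.
For $\rho\ge\rho_0\ge1$, we have $K(\rho)^{-1}\int_{\rho_0}^\rho K\le5e^{-2\rho}$.
With $\mathcal I[V](\rho):=K(\rho)^{-1}\int_{\rho_0}^\rho KF'(V)$, stationary solutions satisfy
\[
V(\rho)=V(\rho_0)+K(\rho_0)V'(\rho_0)\int_{\rho_0}^\rho K^{-1}+\int_{\rho_0}^\rho\mathcal I[V].
\]
So bounded ones satisfy $V'=O(r^{-2})$ and $V=V(\infty)+O(r^{-2})$.
Since $H(\infty)<0$ along $V_A$, we get $\ell_A>0$.

For large $\rho_0$ and $|V(\rho_0)|,|V'(\rho_0)|\le7$, the right-hand side above is a contraction on the ball of radius $10$ in $L^\infty(\rho_0,\infty)$.
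This remains true for complex data if $F'(V)$ is replaced by $4V-V^2$.
Therefore $\ell_A$ is continuous on $\R$ and analytic on $(0,\infty)$.
It is not constant there, as $\ell_0=0$.
This proves (i).

For (ii), solve $V=\ell-\int_\rho^\infty\mathcal I[V]$ by contraction for large $\rho_0$.
The solution depends continuously on $\ell$, satisfies $V'(\rho_0)=0$, and equals $4$ if $\ell=4$.
The function $\tilde H:=H+F(4)\ge\frac12V'^2$ satisfies $\tilde H'\ge-e^{2\rho}\tilde H$.
Hence $\tilde H\le C\tilde H(\rho_0)$ on $(-\infty,\rho_0]$, and $V$ stays close to $4$ when $\ell$ is close to $4$.

In (iii), we may assume that $A,A'>0$.
Then $\varphi:=\Theta_{A'}-\Theta_A$ solves $\cL_A\varphi+\varphi^2=0$, and Lemmas \ref{lem:gauss} and \ref{lem:poh} give $\int G\varphi^2dr=0$.
Since $\Theta_A\le2/5$ and $\Theta_A'\le0$, we have $G<0$.
Thus $\varphi=0$.
\end{proof}

\section{Bubble decomposition}\label{sec:dec}
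In this section, $u$ is as in Theorem \ref{thm:class}.
Our goal is the following.

\begin{proposition}\label{pro:dec}
There are $A$ with $\ell_A=\ell$, an integer $J\ge0$, signs $\iota_j$ and continuous functions $\lambda_j$ such that $\lambda_j/\lambda_{j-1}\to0$ for $1\le j\le J$ and
\begin{equation}\label{eq:dec}
\sup_x|x|^2\Big|u-\theta_A-\sum_{j=1}^J\iota_jU_{\lambda_j}\Big|\to0\quad\mbox{ as }t\to\infty.
\end{equation}
\end{proposition}

We use the Liouville theorem of Bartsch--Pol\'a\v cik--Quittner \cite{BPQ11} (see also \cite{Po20}): a bounded solution of $u_t=u_{xx}+f(u)$ on $\R\times\R$ vanishes if its number of sign changes in $x$ is bounded uniformly in $t$.
By Proposition \ref{pro:prof} (ii), we fix a stationary solution $3<V_*<5$ with $V_*(\infty)\ne|\ell|$.

\begin{lemma}\label{lem:bound}
There is $m$ such that each of $V_*\pm V(\cdot,s)$ has at most $m$ zeros for $s\ge0$.
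Moreover, $|V|\le C$, and for each $\varepsilon>0$,
\begin{equation}\label{eq:far}
|V-\ell|\le\varepsilon+(C+C_\varepsilon e^{-s})r^{-2}.
\end{equation}
\end{lemma}

\begin{proof}
By Duhamel's formula, $|x|^2u$ is bounded and tends to $\ell$ as $|x|\to\infty$, uniformly on bounded time intervals.
Hence $V_*\pm V$ do not vanish for large $|\rho|$, locally uniformly in $s$.
Their zero numbers are therefore finite and nonincreasing \cite{An88}.

Suppose that $V$ is unbounded.
For each $k$, start from a point with $t\ge1$ and $|x|^2|u|\ge k^2$.
As long as possible, move from $(x,t)$ to a point $(x',t')$ with $t'\ge1$,
\[
\big||x'|-|x|\big|+|t'-t|^{1/2}\le\tfrac k4|u(x,t)|^{-1/2},\qquad|u(x',t')|>4|u(x,t)|.
\]
This preserves $|x|^2|u|\ge k^2$.
The steps decrease geometrically, so the process stops at some $(x_k,t_k)$.
Rescale around $(|x_k|,t_k)$ by the length $|u(x_k,t_k)|^{-1/2}\le|x_k|/k$.
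A subsequence converges to a nonzero bounded solution of $u_t=u_{xx}+f(u)$.
The rescalings of $|x|^{-2}V_*$ and of $u(\cdot,1)$ tend to zero.
So the limit either has zero initial data at a finite time, or is entire with at most $m$ sign changes.
Both are impossible, and hence $|V|\le C$.

Since $|x|^{-2}$ and $|x|^{-4}$ are superharmonic, we obtain
\[
|u-e^{t\Delta}u_0|\le Ct|x|^{-4},\qquad\left|e^{t\Delta}(u_0-\ell|x|^{-2})\right|\le\varepsilon|x|^{-2}+C_\varepsilon|x|^{-4}.
\]
Together with $0\le|x|^{-2}-e^{t\Delta}|x|^{-2}\le4t|x|^{-4}$, this gives \eqref{eq:far}.
\end{proof}

By interior estimates, $|V_\rho|\le C$ for $\rho\le0$ and $s\ge1$, and the time translates of $V$ are precompact in $C^{2,1}_{\rm loc}$.
We next introduce a relative energy.
Take a $C^2$ function $\bar V$ which vanishes for $\rho\le0$, is stationary for large $\rho$, and tends to $\ell$.
Put $\Phi:=V-\bar V$ and
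\[
\mathsf e:=K\left[\tfrac12\Phi_\rho^2+F(V)-F(\bar V)-F'(\bar V)\Phi\right]-\left[(K\bar V')'-KF'(\bar V)\right]\Phi.
\]
By \eqref{eq:far}, Lemma \ref{lem:gauss} applies to $r^{-2}\bar V$ and any limit of time translates of $w$.
Hence there is a smooth function $R(s)\to\infty$ with $0\le R'\le1$ such that, for large $s$,
\begin{equation}\label{eq:gau}
|\Phi|+|\Phi_\rho|+|V_s|\le Ce^{-r^2/7}\quad\mbox{ for }0\le\rho\le R(s).
\end{equation}
Define $\cE(s):=\int_{-\infty}^{R(s)}\mathsf e\,d\rho$ and $D(s):=\int_{-\infty}^{R(s)}r^2KV_s^2\,d\rho$.

\begin{lemma}\label{lem:en}
We have $\cE'=-D+o(1)$, and $\cE$ is bounded from below.
\end{lemma}

\begin{proof}
The first claim follows from $\mathsf e_s=(K\Phi_\rho V_s)_\rho-r^2KV_s^2$ and \eqref{eq:gau}.
Multiplying \eqref{eq:sim} by $V$, we find
\begin{equation}\label{eq:neh}
\int_{-\infty}^0\mathsf e\,d\rho=\frac16\int_{-\infty}^0K|V|^3d\rho+\frac12KVV_\rho\Big|_{\rho=0}-\frac12\int_{-\infty}^0r^2KVV_s\,d\rho.
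\end{equation}
The last integral is the derivative of a bounded function of $s$.
Hence $\int_s^{s+1}\cE\ge-C$.
Since $\cE'\le C$, the second claim follows.
\end{proof}

Let $Q(\rho):=e^{2\rho}U(e^\rho)$.
Then $Q''=F'(Q)$ and $\max Q=6$.

\begin{lemma}\label{lem:bub}
Let $s_k\to\infty$ and $\int_{s_k-1}^{s_k+1}D\to0$.
Along a subsequence, there are $A$ with $\ell_A=\ell$, $J\le m$, signs $\iota_j$, and points $\rho_{j,k}\to-\infty$ with diverging mutual distances, such that
\begin{equation}\label{eq:bub}
\Big\|V(\cdot,s_k)-V_A-\sum_{j=1}^J\iota_jQ(\cdot-\rho_{j,k})\Big\|_{L^\infty(\R)}\to0.
\end{equation}
The convergence is $C^1$ near each $\rho_{j,k}$.
If also $D(s_k)\to0$, then $\cE(s_k)$ converges to a point of a countable set $\Sigma$ which does not depend on $(s_k)$.
\end{lemma}

\begin{proof}
Let $\rho_k\to-\infty$.
A subsequence of $V(\rho_k+\rho,s_k+e^{2\rho_k}\tau)$ converges in $C^{2,1}_{\rm loc}$.
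The integral of $D$ is invariant under this scaling, so the limit is independent of $\tau$ and solves $V''=F'(V)$.
By \eqref{eq:H}, $|H|\le CrD^{1/2}+Cr^2$ for $\rho\le0$.
Averaging over $\tau\in[0,1]$ shows that $H=0$ for the limit.
Thus the limit is $0$ or a translate of $\pm Q$.

Every copy of $\pm Q$ produces two zeros of $V_*\mp V$.
Hence we can select a maximal family of $J\le m$ mutually diverging sequences $\rho_{j,k}$ with limits $\iota_jQ$.
Further, $V(\cdot,s_k)$ converges locally to a stationary solution $V_\infty$, and $V_\infty(\infty)=\ell$ by \eqref{eq:far}.
By a diagonal argument, the limits of translates of $V_\infty$ towards $-\infty$ are also $0$ or translates of $\pm Q$.
The bound on the zero numbers then gives $V_\infty(-\infty)=0$.
Since $0$ is a saddle point with exponents $\pm2$, we have $V_\infty=O(r^2)$, and so $V_\infty=V_A$ for some $A$.
If \eqref{eq:bub} failed at some points $\rho_k$, then $\rho_k\to-\infty$ by \eqref{eq:far} and the local convergence.
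These points would yield a further copy of $\pm Q$, contrary to maximality.

Assume that $D(s_k)\to0$.
Multiplying \eqref{eq:sim} by $V$ gives
\[
\int_{-\infty}^0K(V_\rho^2+4V^2-|V|^3)\,d\rho\le C\quad\mbox{ at }s=s_k.
\]
The set $\{\rho<0:|V|>2\}$ has bounded measure by \eqref{eq:bub}.
So $V(\cdot,s_k)$ is bounded in $L^2(-\infty,0)$, and \eqref{eq:bub} also holds in $L^3(-\infty,0)$.
By \eqref{eq:neh} and \eqref{eq:gau}, $\cE(s_k)\to c_A+\frac J6\int Q^3$, where $c_A$ depends only on $A$.
These values form a countable set by Proposition \ref{pro:prof} (i).
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:dec}]
Suppose that $\sigma_k\to\infty$ and $\cE(\sigma_k+3)\ge\cE(\sigma_k)$.
By Lemma \ref{lem:en}, $\int_{\sigma_k}^{\sigma_k+3}D\to0$, and the oscillation of $\cE$ on these intervals tends to zero.
Choose $s_k\in[\sigma_k+1,\sigma_k+2]$ with $D(s_k)\to0$.
By Lemma \ref{lem:bub}, a subsequence of $\cE(\sigma_k)$ converges to a point of $\Sigma$.

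This excludes $\cE\to\infty$.
It also excludes $\liminf\cE<\limsup\cE$.
Indeed, take $c\notin\Sigma$ and $c'>c$ strictly between these limits.
Since $\cE'\le o(1)$, the upward crossings of $[c,c']$ take longer and longer, and their starting times form a sequence $\sigma_k$ as above with $\cE(\sigma_k)=c$.
Therefore $\cE$ has a finite limit, and $\int_{s-1}^{s+1}D\to0$ as $s\to\infty$.

Now Lemma \ref{lem:bub} applies to every sequence $s_k\to\infty$.
The $\omega$-limit set of $V$ in $C_{\rm loc}(\R)$ is connected and countable, so it is a single $V_A$.
Fix $\rho_*$ with $|V_A|<1$ on $(-\infty,\rho_*]$.
For large $s$, the roots of $|V(\rho,s)|=4$ in $(-\infty,\rho_*]$ are simple and different from $\rho_*$.
They cannot reach $-\infty$ in finite time, because $u$ is bounded on bounded time intervals.
Hence they form a fixed number $2J$ of continuous curves.
Define $\lambda_j$ so that the $j$-th pair of roots has the same larger root as $|x|^2U_{\lambda_j}=4$.
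Then \eqref{eq:bub} gives the assertion.
\end{proof}

\section{Modulation parameters}\label{sec:mod}
Let $(\cdot,\cdot)$ be the inner product of $L^2(\R^6)$.
Put $L:=\Delta+2U$, $Z:=2U+y\cdot\nabla U$ and $Z_\lambda:=\lambda^{-2}Z(\cdot/\lambda)$.
On radial functions, the kernel of $L$ is spanned by $Z$.
The only positive spectral value is a simple eigenvalue $\gamma_0$, with an exponentially decaying eigenfunction $Y$; see \cite{CDM20}.
Direct integration gives
\begin{equation}\label{eq:int}
\int_0^\infty Z^2r^5dr=\frac4{15}24^3,\qquad\int_0^\infty UZr^5dr=-\frac16 24^3,
\end{equation}
so that $2(U,Z)=-\frac54(Z,Z)$.
Fix a radial $\cZ\in C_0^\infty(\{1<|y|<2\})$ with $(\cZ,Z)=1$ and $(\cZ,Y)=0$.
Let $T$ be the regular radial solution of
\begin{equation}\label{eq:T}
LT+2U+\tfrac54Z=0,\qquad(1+T,\cZ)=0.
\end{equation}
By \eqref{eq:int}, $r^5(ZT'-Z'T)=O(r^{-2})$.
Hence $T=O(r^{-2})$ and $T'=O(r^{-3})$.
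Put $P:=1+T$, so that $LP=-\frac54Z$.
Fix a radial $\cY\in C_0^\infty(\{1<|y|<2\})$ with $(\cY,Y)=1$ and $(\cY,P)=0$.

We call $(g,\lambda,E)$ a \emph{triple} if $g$ is radial and bounded on compact time intervals, $\lambda>0$ is $C^1$, and
\[
(\partial_t-\Delta)(U_\lambda+g)=f(U_\lambda+g)+E,\qquad(\phi,\cZ)=0,\qquad\phi(y,t):=g(\lambda(t)y,t).
\]
With $\beta:=\dot\lambda/\lambda$ and some $|N|\le g^2$, a triple satisfies
\begin{align}
g_t-\Delta g&=2U_\lambda g+\beta Z_\lambda+N+E,\label{eq:g}\\
\lambda^2\phi_t&=L\phi+\beta Z+\lambda^2(\beta y\cdot\nabla\phi+N+E).\label{eq:phi}
\end{align}
If $\lambda^2|\phi|$ is small on $\{1<|y|<2\}$, then pairing \eqref{eq:phi} with $\cZ$ gives
\begin{equation}\label{eq:beta}
\beta=-(\phi,L\cZ)+O\Big(\lambda^2\sup_{1<|y|<2}(\phi^2+|E|)\Big).
\end{equation}
We use the norm $\|g\|_\lambda:=\sup_x|g(x)|/(1+\lambda/|x|)$.
Note that $|f(a+b)-f(a)-f(b)|\le2|ab|$ and $U_\lambda(1+\lambda/|x|)\le C\lambda|x|^{-3}$.
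Hence, for any length $\varrho$ with $\lambda/\varrho$ small,
\begin{equation}\label{eq:peel}
\left\{\begin{aligned}&\|g\|_\lambda\le M\varrho^{-2},\\&|E|\le M\varrho^{-2}\lambda|x|^{-3}\end{aligned}\right.
\quad\Longrightarrow\quad
\left\{\begin{aligned}&|\beta|\le C_M\varrho^{-2},\\&|g_t-\Delta g-f(g)|\le C_M\varrho^{-2}\lambda|x|^{-3}.\end{aligned}\right.
\end{equation}
This allows us to remove bubbles one at a time.

In the following proposition, we omit the index of the sequence.
Convergence in $L^1_{\rm ul}$ means convergence in $L^1$, uniformly over all unit balls.

\begin{proposition}\label{pro:key}
Consider a sequence of triples on intervals $[\alpha,0]$, $-1/2\le\alpha\le0$, such that, with $\mu:=\lambda(0)$ and a fixed $M$,
\begin{equation}\label{eq:hyp}
\|g\|_\lambda\le M,\qquad|E|\le\eta\lambda|x|^{-3},\qquad\mu^2\le\eta\to0.
\end{equation}
Put $\Gamma:=(1+|x|/\mu)^{-2}+\eta\mu/|x|$.
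Assume that either $\alpha=-1/2$, or the data are \emph{prepared}.
The latter means that, for some bounded sequences $p^0\in W^{1,\infty}(\R^6)$ and $c^0\in\R$, we have $|g(\cdot,\alpha)-p^0|\le C\Gamma$ and $\phi(\cdot,\alpha)-p^0(0)P-c^0Y\to0$ locally uniformly in $y\ne0$.
\begin{enumerate}
\item[(a)] There is a bounded sequence $p\in W^{1,\infty}$ with $|g(\cdot,0)-p|\le C\Gamma$.
\item[(b)] Suppose that $g(\cdot,0)\to p_\infty\in W^{1,\infty}$ in $L^1_{\rm ul}$.
Put $b:=p_\infty(0)$ and $c:=(\phi(\cdot,0),\cY)$.
Then, at $t=0$,
\[
\|g-p_\infty-(bT+cY)(\cdot/\mu)\|_\mu\to0,\qquad\beta\to\tfrac54b,\qquad\mu^2(\phi_t,\cY)-\gamma_0c\to0.
\]
\item[(c)] If in addition \eqref{eq:hyp} holds on $[-1/2,1/2]$, then $c\to0$.
\end{enumerate}
\end{proposition}

The proof rests on a Liouville theorem.

\begin{lemma}\label{lem:liou}
Let $\phi$ be a radial solution of $\phi_\tau=L\phi+\beta(\tau)Z$ on a time interval $I$.
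Assume that $\beta\in L^\infty$, $(\phi,\cZ)=0$ and $|\phi-b|\le C(1+|y|)^{-2}$ for a constant $b$.
Suppose that either $\inf I=-\infty$, or $\phi\in bP+\R Y$ at the initial time of $I$.
Then $\phi=bP+ce^{\gamma_0\tau}Y$ for some constant $c$.
If $I=\R$, then $c=0$.
\end{lemma}

\begin{proof}
Subtracting $bP$, we may assume that $b=0$.
For every $\tau_0$, the function $\phi-Z\int_{\tau_0}^\tau\beta$ solves the homogeneous equation.
If $I$ has an initial time, uniqueness and $(\phi,\cZ)=0$ give the claim.

Let $\inf I=-\infty$.
The above function is $O((1+|y_0|)^{-2})$ on the backward cylinder of size $(1+|y_0|)/2$ at $(y_0,\tau_0)$.
Interior estimates give $|\nabla^i\phi|\le C(1+|y|)^{-2-i}$ for $i\le2$.
Hence $L\phi$ is an ancient solution of the homogeneous equation which is bounded in $L^2$.
By the spectral theorem, $L\phi=c\gamma_0e^{\gamma_0\tau}Y+c'Z$.
Integration by parts gives $(L\phi,Z)=0$, so $c'=0$.
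Thus $\phi-ce^{\gamma_0\tau}Y$ is a multiple of $Z$, and it vanishes by orthogonality.
The last claim follows from boundedness.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:key}]
By \eqref{eq:beta} and continuity, $|\beta|\le C$, and $\lambda$ is comparable to $\mu$.
In the variable $y=x/\mu$, we have
\[
-\mu^2\Delta_x\Gamma\ge4|y|^{-1}(1+|y|)^{-3}+3\eta|y|^{-3},\qquad g^2\le C(1+|y|^{-3}).
\]
So the right-hand side of \eqref{eq:g} equals $F_1+F_2$ with $|F_1|\le C$ and $|F_2|\le-C\Delta\Gamma$.
Let $p_t-\Delta p=F_1$, with datum $g(\cdot,\alpha)$ if $\alpha=-1/2$ and datum $p^0$ otherwise.
By comparison, $|g-p|\le C\Gamma$.
For $t\ge\max\{\alpha,-1/4\}$, the function $p$ is bounded, Lipschitz in $x$ and H\"older in $t$, uniformly along the sequence.
This proves (a).

In (b), $\Gamma\to0$ in $L^1_{\rm ul}$, and so $p(\cdot,0)\to p_\infty$ uniformly.
The functions $g(\mu y,\mu^2\tau)$ solve the equation of Lemma \ref{lem:liou} up to errors which tend to zero in $L^1_{\rm loc}$ and locally uniformly in $y\ne0$.
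Along a subsequence, they converge locally uniformly in $y\ne0$, and $\beta$ converges weakly.
If $\alpha/\mu^2$ stays bounded, the convergence holds up to the initial time, since the data are prepared.
By $|g-p|\le C\Gamma$, the limit satisfies the assumptions of Lemma \ref{lem:liou}.
Hence $\phi(\cdot,0)-bP-cY\to0$ locally uniformly in $y\ne0$, and (c) follows as well.

On the sets $|y|\ge R$ and $|y|\le1/R$, the bound in (a) shows that the contribution to the norm in (b) is at most $C/R+o(1)$.
This proves the first limit.
The second follows from \eqref{eq:beta}, and the third from pairing \eqref{eq:phi} with $\cY$.
\end{proof}

For given signs and scales, we write $g^{(J+1)}:=u$ and
\[
g^{(j)}:=u-\sum_{i=j}^J\iota_iU_{\lambda_i},\quad E^{(j)}:=(\partial_t-\Delta)g^{(j+1)}-f(g^{(j+1)}),\quad q_j:=\frac{\lambda_j}{\lambda_{j-1}},\quad\beta_j:=\frac{\dot\lambda_j}{\lambda_j}.
\]
Note that $E^{(J)}=0$.
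Under the conditions
\begin{equation}\label{eq:orth}
\big(g^{(j)}(\lambda_j\,\cdot\,,t),\cZ\big)=0\qquad(1\le j\le J),
\end{equation}
$(\iota_jg^{(j)},\lambda_j,\iota_jE^{(j)})$ is a triple.
Rescaling a triple by $\varrho$ at $t_k$ means passing to $\varrho^2g(\varrho x,t_k+\varrho^2t)$, $\lambda/\varrho$ and $\varrho^4E$.

\begin{proof}[Proof of Theorem \ref{thm:class}]
\emph{Step 1.}
Start from Proposition \ref{pro:dec}.
Since $(Z,\cZ)=1$, the implicit function theorem allows us to change $\lambda_J,\dots,\lambda_1$ successively by factors $1+o(1)$ so that they are $C^1$ and satisfy \eqref{eq:orth}.
By \eqref{eq:dec},
\begin{equation}\label{eq:weak}
|g^{(j)}|\le o(1)|x|^{-2}+C\lambda_{j-1}^{-2}\qquad(1\le j\le J+1).
\end{equation}
If $\lambda_i\dot\lambda_i\to0$ for all $i>j$, then $\lambda_j^4E^{(j)}\to0$ on $\{\lambda_j<|x|<2\lambda_j\}$, and \eqref{eq:beta} gives $\lambda_j\dot\lambda_j\to0$.
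Hence $\lambda_j\dot\lambda_j\to0$ for all $j\ge1$.

We shall use the following doubling property.
Let $M(t)$ be continuous and let $0\le i\le J$.
If $M\lambda_i^2$ is unbounded as $t\to\infty$, then there are $t_k\to\infty$ with
\begin{equation}\label{eq:doub}
M(t_k)\lambda_i(t_k)^2\to\infty,\qquad M(t)\le2M(t_k)\ \mbox{ for }|t-t_k|\le1/M(t_k).
\end{equation}
Indeed, start from a time with $M\lambda_i^2\ge k$, and move to a time violating the second condition as long as there is one.
The total displacement is at most $2\lambda_i^2/k$, and $\lambda_i^2$ has bounded derivative.

\emph{Step 2.}
We claim that $\|u(t)\|_\infty\lesssim\lambda_J^{-2}$.
Otherwise, apply \eqref{eq:doub} to $M=\|u(t)\|_\infty$ and $i=J$, and rescale by $M(t_k)^{-1/2}$.
At time $0$, the rescaled solutions are uniformly Lipschitz and have supremum $1$.
But they tend to zero uniformly away from the origin by \eqref{eq:weak}, a contradiction.
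Consequently, $\lambda_J^2u(\lambda_J\cdot,t)$ is uniformly Lipschitz, and \eqref{eq:dec} improves to the estimate of $v$ in \eqref{eq:tower}.

\emph{Step 3.}
Put $b_1:=A$ and $b_j:=\iota_{j-1}$ for $j\ge2$.
We prove, by downward induction on $j\ge1$, that
\begin{equation}\label{eq:ind}
\|g^{(j)}\|_{\lambda_j}\lesssim\lambda_{j-1}^{-2},\qquad|E^{(j-1)}|\lesssim\frac{\lambda_j}{\lambda_{j-1}^2|x|^3},\qquad\lambda_{j-1}^2\beta_j\to\frac54\iota_jb_j,
\end{equation}
and that $\iota_j=-\iota_{j-1}$ and $q_j/q_{j-1}^2\to0$ if $j\ge2$.
Set $\lambda_{J+1}=q_{J+1}=0$.
Step 2 or the induction hypothesis gives $|g^{(j)}|\lesssim\lambda_j^{-2}(1+\lambda_{j+1}/|x|)$.
Together with \eqref{eq:weak}, this shows that $M:=\|g^{(j)}\|_{\lambda_j}=o(\lambda_j^{-2})$.
The induction hypothesis also gives
\begin{equation}\label{eq:Ej}
|E^{(j)}|\lesssim(q_{j+1}/q_j^2)\,\lambda_{j-1}^{-2}\lambda_j|x|^{-3},\qquad q_{j+1}/q_j^2\to0.
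\end{equation}

Suppose that $M\lambda_{j-1}^2$ is unbounded.
Choose $t_k$ by \eqref{eq:doub}, and rescale the $j$-th triple by $M(t_k)^{-1/2}$.
Then \eqref{eq:hyp} holds on $[-1/2,1/2]$, and $p_\infty=0$ by \eqref{eq:weak}.
Proposition \ref{pro:key} shows that the rescaled norm tends to zero, whereas it equals $1$.
This proves the first bound in \eqref{eq:ind}, and the second follows from \eqref{eq:peel}.
Next, rescale by $\lambda_{j-1}(t_k)$ at arbitrary times $t_k\to\infty$.
Proposition \ref{pro:key} applies with $p_\infty=\iota_1\Theta_A$ if $j=1$ and $p_\infty=\iota_j\iota_{j-1}U$ if $j\ge2$.
It yields the limit in \eqref{eq:ind}.

For $j\ge2$, Step 1 now shows that the logarithmic derivatives of both $q_j$ and $q_j/q_{j-1}^2$ are $\lambda_{j-1}^{-2}(\frac54\iota_j\iota_{j-1}+o(1))$.
Since $q_j\to0$, we must have $\iota_j\iota_{j-1}=-1$.
Since $\int^\infty\lambda_{j-1}^{-2}dt=\infty$, we get $q_j/q_{j-1}^2\to0$.
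This closes the induction and proves \eqref{eq:laws}.
Similarly, $q_1\to0$ and $t\dot q_1/q_1\to\frac54\iota_1A-\frac12$ force $\iota_1A\le2/5$.

Finally, let $J=1$.
Proposition \ref{pro:key} gives $t\|v-At^{-1}T(\cdot/\lambda_1)\|_{\lambda_1}\to0$.
Near $y=0$, the function $t\phi$ is bounded in $L^2$.
By Step 2, it solves, on the time scale $\lambda_1^2$, a linear equation with bounded coefficients and bounded source.
So it is equicontinuous there, and the convergence is uniform.
\end{proof}

\section{Construction of towers}\label{sec:con}
To include the endpoint $A=2/5$, we allow a general background.

\begin{proposition}\label{pro:con}
Let $A\le2/5$ and $J\ge1$.
Let $\theta$ be a radial solution for $t\ge1$, with $\theta(\cdot,1)$ bounded, which is a tower of type $(A,0,1)$.
Assume that
\[
\nu(t):=t^{-1/2}\exp\Big(\frac54\int_1^t\theta(0,\tau)\,d\tau\Big)\quad\mbox{ satisfies }\quad\int_1^\infty\nu^\kappa\,\frac{dt}t<\infty\ \mbox{ for all }\kappa>0.
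\]
Then for large $t_0$, there is a radial solution $u$ on $[t_0,\infty)$ which is a tower of type $(A,J,1)$, such that $u(\cdot,t_0)-\theta(\cdot,t_0)$ has Gaussian decay and $q_1/\nu$ has a positive limit.
\end{proposition}

Since $t\dot\nu/\nu\to\frac54A-\frac12$, the assumption implies that $\nu\to0$.
Choose $0<\delta<1/2$ such that $-\gamma$ is not an eigenvalue of $\cL_A$, where $\gamma:=\delta(\frac12-\frac54A)$.
This is possible also for $A=2/5$, because $\cL_A\le2|A|-2$.
Let $X_+$ be the finite dimensional span of the eigenfunctions with eigenvalues greater than $-\gamma$.
Subscripts $\pm$ denote the projections onto $X_+$ and its orthogonal complement in $L^2_K$.
Put $\epsilon:=\nu^\delta$ and $\iota_j:=(-1)^{j-1}$.
Given $u$ and scales satisfying \eqref{eq:orth}, define
\[
\zeta(z,s):=t\Big(u-\theta-\chi(z)\sum_{j=1}^J\iota_jU_{\lambda_j}\Big),\qquad\xi:=\frac\zeta\epsilon,\qquad a_j:=\lambda_{j-1}^2\big(g^{(j)}(\lambda_j\cdot),\cY\big).
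\]
Let $\cD$ be the product of the closed unit ball of $X_+$ and $[-1,1]^J$.

We first choose the initial data.
Put $\mu_0:=\sqrt{t_0}$, $\mu_1:=\nu(t_0)\mu_0$, and $\mu_j/\mu_{j-1}:=(\mu_{j-1}/\mu_{j-2})^4$ for $j\ge2$.
For $(\xi^0,c_1,\dots,c_J)$ in a bounded subset of $X_+\times\R^J$, define successively
\[
\begin{aligned}
h_0&:=\theta(\cdot,t_0)+t_0^{-1}\epsilon(t_0)\,\xi^0(x/\mu_0)-(1-\chi(x/\mu_0))\sum_{j=1}^J\iota_jU_{\mu_j},\\
\omega_j&:=\chi\big(x/\sqrt{\mu_j\mu_{j-1}}\big)\left[h_{j-1}(0)T+\mu_{j-1}^{-2}c_jY+d_jZ\right](x/\mu_j),\\
h_j&:=h_{j-1}+\iota_jU_{\mu_j}+\omega_j,
\end{aligned}
\]
where $d_j:=-(h_{j-1}(\mu_j\cdot)-h_{j-1}(0),\cZ)$.
Let $u(\cdot,t_0):=h_J$ and $\lambda_j(t_0):=\mu_j$.
Then $g^{(j)}(\cdot,t_0)=h_{j-1}+\sum_{i\ge j}\omega_i$.
Since $\omega_i$ vanishes for $|x|\ge\mu_{i-1}$, the conditions \eqref{eq:orth} hold at $t_0$.
We continue the scales in time by the implicit function theorem.

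By induction, $\mu_j^2h_j(\mu_j\cdot)$ is bounded in $W^{1,\infty}$.
As $t_0\to\infty$, it converges uniformly to $\Theta_A$ if $j=0$ and to $\iota_jU$ if $j\ge1$.
Moreover, $d_j=O(q_j\mu_{j-1}^{-2})$, and for $i>j$,
\begin{equation}\label{eq:om}
|\omega_j|\le\frac C{\mu_{j-1}^2}\Big(1+\frac{|x|}{\mu_j}\Big)^{-2},\qquad|\omega_i|\le\frac{C\mu_i}{\mu_{i-1}^2|x|}\le\frac{Cq_j\mu_j}{\mu_{j-1}^2|x|}.
\end{equation}
Thus the data of the $j$-th triple, rescaled by a length comparable to $\mu_{j-1}$, are prepared with $\eta=Cq_j$.
Also $\zeta=\epsilon\xi^0+O(\nu)$ in $L^2_K$ at $t_0$.
So the affine map $(\xi^0,c)\mapsto(\xi_+,a)(t_0)$ tends to the identity as $t_0\to\infty$.
We may therefore use $(\xi_+,a)(t_0)\in\cD$ as the parameter.

With $M:=1+(1+|A|)(1+\|T\|_\infty)+\|Y\|_\infty$, consider the conditions
\begin{gather}
\tfrac12\le q_1/\nu\le2,\qquad q_j\le q_{j-1}^3\quad(j\ge2),\label{eq:B1}\\
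\|g^{(j)}\|_{\lambda_j}\le M\lambda_{j-1}^{-2}\quad(j\ge1),\qquad\|\xi_-\|_{L^2_K}\le1,\label{eq:B2}\\
(\xi_+,a)\in\cD.\label{eq:B3}
\end{gather}
They hold at $t_0$ if $t_0$ is large.

\begin{lemma}\label{lem:boot}
Let $t_0$ be large, and suppose that \eqref{eq:B1}--\eqref{eq:B3} hold on $[t_0,t]$.
Then the inequalities in \eqref{eq:B1} and \eqref{eq:B2} are strict at $t$.
Moreover, each of $\|\xi_+\|_{L^2_K}^2,a_1^2,\dots,a_J^2$ has positive derivative at $t$ if it equals $1$.
\end{lemma}

\begin{proof}
Here $o(1)$ refers to $t_0\to\infty$, uniformly in $t$ and in the parameter.

\emph{Step 1.}
By \eqref{eq:peel}, \eqref{eq:B1} and downward induction,
\begin{equation}\label{eq:apr}
|\beta_j|\le C\lambda_{j-1}^{-2},\qquad|E^{(j-1)}|\le C\lambda_j\lambda_{j-1}^{-2}|x|^{-3}.
\end{equation}
Take any sequence of such solutions and times with $t_0\to\infty$.
Rescale the $j$-th triple at $t$ by $\lambda_{j-1}(t)$, and put $\alpha:=\max\{-1/2,(t_0-t)/\lambda_{j-1}(t)^2\}$.
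Since $q_{j+1}/q_j^2\le q_j$, Proposition \ref{pro:key} applies with $\eta=Cq_j(t)$.
For $j\ge2$, \eqref{eq:B2} for $j-1$ gives $p_\infty=-U$.
For $j=1$, the bound $\|\zeta\|_{L^2_K}\le2\epsilon$ gives $p_\infty=\Theta_A$.
As $|a_j|\le1$, we obtain
\[
\lambda_{j-1}^2\|g^{(j)}\|_{\lambda_j}\le M-1+o(1),\qquad\lambda_j^2\dot a_j=\gamma_0a_j+o(1),
\]
and $\lambda_{j-1}^2\beta_j=-\frac54+o(1)$ for $j\ge2$.
In particular, $q_j/q_{j-1}^3$ is decreasing for $j\ge2$.
This proves the assertions on $g^{(j)}$, $a_j$ and $q_j$ ($j\ge2$).

\emph{Step 2.}
By \eqref{eq:apr}, and since $t\theta\to\Theta_A$ uniformly,
\[
\zeta_s=\cL_A\zeta+\mathcal R,\qquad|\mathcal R|\le o(1)|\zeta|+\zeta^2+C\nu r^{-3}\mathbf 1_{r\le2}.
\]
Here the cutoff contributes $O(\nu^2)$ on $1\le r\le2$.
By \eqref{eq:B2}, $|\zeta|\le C(1+\nu/r)$.
With $\|\zeta\|_{L^2_K}\le2\epsilon$, this gives $\|\zeta\|_{L^3}=o(1)$.
H\"older's and Sobolev's inequalities then yield
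\[
\Big|\int\mathcal R\varphi K\,dz\Big|\le\big(o(1)\|\zeta\|_{H^1_K}+C\nu\big)\|\varphi\|_{H^1_K}.
\]
For unit vectors $\varphi\in X_+$, which are bounded functions, the left-hand side is $o(\epsilon)$.
Since $\epsilon_s/\epsilon=-\gamma+o(1)$ and $\nu=o(\epsilon)$, the spectral gap gives $c>0$ such that
\[
\frac d{ds}\|\xi_-\|_{L^2_K}^2\le-c\|\xi_-\|_{H^1_K}^2+o(1),\qquad\frac d{ds}\|\xi_+\|_{L^2_K}^2\ge c\|\xi_+\|_{L^2_K}^2-o(1).
\]
As $\xi_-=o(1)$ at $t_0$, the assertions on $\xi_\pm$ follow.

\emph{Step 3.}
It remains to control $q_1$.
Let $y=x/\lambda_1$, and let $p$ be given by Proposition \ref{pro:key} (a) for $j=1$.
As a function of $z$, $p-t\theta$ is uniformly Lipschitz and has $L^2$ norm $O(\epsilon)$ on each unit ball.
In six dimensions, this implies that it is $O(\epsilon^{1/4})$.
Hence
\begin{equation}\label{eq:quant}
t|g^{(1)}-\theta|\le C\left((1+|y|)^{-2}+\nu|y|^{-1}+\epsilon^{1/4}\right).
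\end{equation}
Put $R:=\nu^{-1/3}$, $Z_R:=\chi(y/R)Z$ and $I:=\lambda_1^2(\phi,Z_R)$, where $\phi=g^{(1)}(\lambda_1y,t)$.
Then $|I|\le C\nu^2R^2$, and \eqref{eq:phi} gives
\[
\dot I=(\phi,LZ_R)+\beta_1(Z,Z_R)+O(\nu/t).
\]
The function $LZ_R$ is $O(R^{-6})$ and supported in $R\le|y|\le2R$.
On this set, $t|\phi-\theta(0,t)|\le C\epsilon^{1/4}$ by \eqref{eq:quant}.
Further, $(1,LZ_R)=2(U,Z_R)=-\frac54(Z,Z)+O(R^{-2})$.
Therefore
\begin{equation}\label{eq:law}
\frac d{dt}\left[\log\frac{q_1}\nu-\frac I{(Z,Z)}\right]=O\left(t^{-1}\nu^{\delta/4}\right).
\end{equation}
By the assumption on $\nu$, $\log(q_1/\nu)=o(1)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:con}]
Suppose that, for every parameter, \eqref{eq:B1}--\eqref{eq:B3} hold only up to a finite time $t_*$.
By \eqref{eq:apr}, the scales stay bounded away from zero up to $t_*$, so $|u|\le C(1+|x|^{-1})$.
Thus the potential $|u|$ is bounded in $L^4$ on unit balls.
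Since $4>6/2$, $u$ stays bounded, and $u$ and the scales extend beyond $t_*$.
By Lemma \ref{lem:boot}, $(\xi_+,a)$ leaves $\cD$ transversally at $t_*$, while the other conditions are strict.
Hence $t_*$ depends continuously on the parameter, and $t_*=t_0$ on $\partial\cD$.
Then $(\xi_+,a)(t_*)$ defines a retraction of $\cD$ onto $\partial\cD$, contrary to Brouwer's theorem.

So some solution satisfies \eqref{eq:B1}--\eqref{eq:B3} for all $t\ge t_0$.
By Theorem \ref{thm:class}, it is a tower, and its profile is $\Theta_A$ because $\zeta\to0$.
Since $|x|^2|g^{(1)}|\le M(r^2+q_1r)$, we get \eqref{eq:dec} with our scales $\lambda_j$.
Hence the type is $(A,J,1)$.
Finally, $q_1/\nu$ converges by \eqref{eq:law}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exist}]
If $A<2/5$, take $\theta=\theta_A$, for which $\nu=t^{5A/4-1/2}$.
If $A=2/5$, take the solution with
\[
\theta(x,1)=\left(1-(\log(e+|x|^2))^{-1/2}\right)\Theta_A(|x|).
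\]
Then $0\le\theta\le\theta_A$.
By Theorem \ref{thm:class} and Proposition \ref{pro:prof} (iii), $\theta$ is a tower of type $(A,0,1)$.
The difference $\theta_A-\theta$ is a supersolution of the heat equation.
Hence $t\theta(0,t)\le\frac25-c(\log t)^{-1/2}$ for $t\ge2$, and $\nu\le Ce^{-c\sqrt{\log t}}$.
In both cases, Proposition \ref{pro:con} applies.
We then shift $t_0$ to $0$.
This does not affect the assertions, because $|\partial_t\theta_A|\le Ct^{-1}(t+|x|^2)^{-1}$.

Let $J=1$ and $A<2/5$.
For $r\le3$, \eqref{eq:rem} follows from \eqref{eq:quant} and $|v|\lesssim t^{-1}$.
For $r\ge2$, $\zeta$ solves a homogeneous linear equation with bounded potential.
Interior estimates and $\|\zeta\|_{L^2_K}\le2\epsilon$ give $|\zeta|\lesssim\epsilon e^{-r^2/9}$ for $r\ge3$, which completes the proof of \eqref{eq:rem}.

If $J=1$ and $0\le A\le2/5$, then $X_+=\{0\}$.
By \eqref{eq:om}, $|\omega_1|\le C\nu(t_0)U_{\mu_1}$ on the support of $\omega_1$, and so $u(\cdot,t_0)\ge0$.
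If $A<0$, then $u$ is positive at the origin and negative near infinity.
\end{proof}

\section{Threshold solutions}\label{sec:pos}
Theorem \ref{thm:pos} (i) follows from Theorem \ref{thm:class} and Proposition \ref{pro:prof} (iii), since a nonnegative tower has no negative bubble.
The global existence in (ii) is proved by intersection comparison with bubbles, following the idea of \cite{GV97}; see also \cite{Qu16}.

\begin{proof}[Proof of Theorem \ref{thm:pos} (ii)]
Let $u^\alpha$ be the solution with datum $u_0+\alpha\psi_0$.
Kaplan's eigenfunction argument gives $\alpha_*<\infty$.
Suppose that $u^{\alpha_*}$ blows up at a finite time $t^*$.
Then $\alpha_*>0$.
Put $t_1:=t^*/2$, and let $\alpha_*/2\le\alpha<\alpha_*$.
The global solutions $u^\alpha$ are uniformly bounded in $C^1$ at $t_1$, and satisfy $u^\alpha\ge c>0$ on $\overline{B_1}\times[t_1,t^*+2]$.

Let $\mu$ be small, and put $d:=u^\alpha-U_\mu$.
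At a zero of $d(\cdot,t_1)$ in $B_1$, $|x|$ is comparable to $\mu^{1/2}$, and so $-\partial_{|x|}U_\mu\ge c'\mu^{-1/2}$.
Hence $d(\cdot,t_1)$ has exactly one zero in $0\le|x|\le1$.
Also $d\ge c/2$ on $\partial B_1\times[t_1,t^*+2]$, so the number of sign changes in $B_1$ stays at most one.
Suppose that $d(0,t_2)>0$ for some $t_2\in[t_1,t^*]$.
Then $d\ge0$ on $B_1\times[t_2,t^*+2]$.
By comparison with the heat equation, $d(\cdot,t_2+1)\ge c''>0$ in $B_1$, with $c''$ independent of $\mu$.
Let $\Psi>0$ be the first Dirichlet eigenfunction of $L$ in a large ball, with eigenvalue $\gamma_1>0$.
The mean $\bar d$ of $d$ with weight $\Psi(x/\mu)$ satisfies $\bar d'\ge\gamma_1\mu^{-2}\bar d+\bar d^2$.
It blows up within time $O(\mu^2|\log\mu|)<1$ after $t_2+1$, a contradiction.
Thus $u^\alpha(0,t)\le\mu^{-2}$ on $[t_1,t^*]$ for one fixed $\mu$.

The doubling argument of Lemma \ref{lem:bound}, applied to this family of positive solutions, gives $u^\alpha\le C|x|^{-2}$ for $t\ge t_1$, uniformly in $\alpha$.
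Both bounds pass to $u^{\alpha_*}$.
Rescale $u^{\alpha_*}$ around the origin by its supremum norm, at times $t_k\to t^*$ where this norm attains its running maximum.
The limit is a nonnegative ancient solution which is nonzero at time $0$ and vanishes at $x=0$.
This contradicts the strong maximum principle.
Hence $u^{\alpha_*}$ is global.

Suppose that $J=0$ for $u^{\alpha_*}$.
The function $\Theta_{1/2}-\Theta_A$ is annihilated by $\cL+\Theta_{1/2}+\Theta_A\le-1$, so it has no zero.
Since $\ell_{1/2}>\ell_A$, it is bounded from below by $c(1+r)^{-2}$.
By \eqref{eq:tower} and continuous dependence in the norm $\sup(1+|x|^2)|\cdot|$, there are $t$ and $\alpha>\alpha_*$ with $u^\alpha(\cdot,t)\le\theta_{1/2}(\cdot,t)$.
Then $u^\alpha$ is global, contrary to the definition of $\alpha_*$.
So $J=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pos} (iii)]
Here $A=2/5$, and we now write $\nu:=\lambda_1/\sqrt t$.
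By \eqref{eq:laws}, $\nu_s/\nu\to0$.
Put $\varphi:=w-\Theta_A$, $W:=\chi(z)U_\nu(z)$ and $h:=\varphi-W$.
Then
\[
\varphi_s=\cL_A\varphi+\varphi^2,\qquad h_s=\cL_Ah+h^2+S,\qquad S:=2Wh+\cL_AW+W^2-W_s.
\]
By Theorem \ref{thm:class}, $h=AT(z/\nu)+o(1)$ uniformly.
Therefore $|S|\le CU_\nu\mathbf 1_{r\le2}$ and $h^2\le\frac1{10}|h|+CU_\nu\mathbf 1_{r\le2}$.

Consider $B:=\nu^2\big(\chi(z/2)(\nu^2+r^2)^{-1}+C_1e^{-r^2/5}\big)$.
We have $-\Delta(\nu^2+r^2)^{-1}\ge4(\nu^2+r^2)^{-2}$, and $\cL_Ae^{-r^2/5}\le-\frac35e^{-r^2/5}$ by \eqref{eq:bar}.
Hence, for large $C_1$ and $s$,
\[
B_s-\cL_AB-\tfrac1{10}B\ge cU_\nu\mathbf 1_{r\le2}.
\]
For large $|x|$, $u-\theta_A$ vanishes at $t=0$ and solves a linear equation with bounded potential.
So $h=O(e^{-r^2/5})$ at each fixed time.
By comparison, $|h|\lesssim B$.
Interior estimates then give
\begin{equation}\label{eq:h}
|h|+(\nu+r)|h_r|\lesssim\frac{\nu^2}{(\nu+r)^2}\quad(r\le2),\qquad|h|+|h_r|\lesssim\nu^2e^{-r^2/6}\quad(r\ge1).
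\end{equation}

Write $\mathsf n:=\nu^4|\log\nu|$, and let all integrals be taken with respect to $dr$.
Since $\Theta_A=\frac25-\frac7{150}r^2+O(r^4)$, the function in Lemma \ref{lem:poh} satisfies $G=-\frac4{15}r^7+O(r^9)$.
Also $U_\nu=24^2\nu^2r^{-4}+O(\nu^4r^{-6})$ for $r\ge\nu$.
Thus \eqref{eq:poh} and \eqref{eq:h} give
\begin{equation}\label{eq:right}
\int\Lambda\varphi\,\varphi_s=-\int G\varphi^2=\frac4{15}24^4\,\mathsf n+O(\nu^4).
\end{equation}

We expand the left-hand side with $\varphi=W+h$.
Note that $W_s=-(\nu_s/\nu)\chi Z_\nu$ and $\Lambda U_\nu=r^5Z_\nu+O(r^7U_\nu)$ for $r\le2$.
By \eqref{eq:int} and \eqref{eq:h}, with $I:=\int\Lambda W\,h=O(\mathsf n)$,
\[
\int\Lambda W\,W_s=-\frac2{15}24^3(\nu^2)_s+o(\mathsf n),\qquad\int\Lambda W\,h_s=I_s+o(\mathsf n),\qquad\int\Lambda h\,W_s=o(\mathsf n).
\]
For the last term, we apply \eqref{eq:poh} to $h$ and obtain
\[
\int\Lambda h\,h_s=-\int Gh^2+\int\Lambda h\,S=\int_\nu^1\Lambda h\,S+O(\nu^4).
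\]
For $\nu\le r\le1$, we have $\Lambda h=r^4(r^2h)_r+O(\nu^2r^5)=O(\nu^2r^3)$ and
\[
S=-\left(\tfrac15+o(1)\right)24^2\nu^2r^{-4}+O(\nu^4r^{-6}+\nu^2r^{-2}).
\]
The product of the leading terms is a constant multiple of $\nu^2(r^2h)_r$, whose integral is $O(\nu^4)$.
Hence $\int\Lambda h\,h_s=o(\mathsf n)$.

Put $X:=\nu^2-\frac{15}2\,24^{-3}I=(1+o(1))\nu^2$.
Inserting these expansions in \eqref{eq:right}, we find
\[
X_s=-(48+o(1))\,\mathsf n=-(24+o(1))X^2|\log X|.
\]
Thus $1/X=(24+o(1))s\log s$.
Since $\|u(t)\|_\infty=(1+o(1))/(t\nu^2)$, the proof is complete.
\end{proof}

\end{document}
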